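\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\T}{\mathscr{F}}
\newcommand{\oo}{\mathscr{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\mbar}{\overline{\mathcal{M}}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\vd}{\mathrm{vd}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}

\title[Logarithmic invariance under ordinary flops]{Invariance of logarithmic Gromov--Witten theory under ordinary flops}
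\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\dashrightarrow X'$ be an ordinary flop over an arbitrary smooth base, and let $D$ be a simple normal crossings divisor on $X$. We prove that the logarithmic Gromov--Witten theories of $(X,D)$ and of its proper transform agree \emph{in all genera}, after analytic continuation along the extremal ray, exactly when every component of $D$ has degree zero on that ray. The divisor need not be transverse to the exceptional locus, and the generating functions are rational. The invariance holds more generally for flops between small resolutions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The $K$-equivalence conjecture predicts that a flop changes Gromov--Witten theory only by an analytic continuation. For threefolds this goes back to Li and Ruan \cite{LR}. For ordinary flops of any dimension it was proved in genus zero by Lee, Lin, Qu and Wang \cite{LLQW}, completing the series \cite{LLW,LLW1,LLW2}. Their theorem includes the invariants relative to a smooth divisor pulled back from the base of the flop. When that base is a point, all genera are treated in \cite{ILLW}; see also \cite{CT,DS}. Genus zero results for other wall-crossings appear in \cite{GW,GYY} and, for toric wall-crossings of pairs, in \cite{Yo}.

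In this paper we extend the theorem of \cite{LLQW} to all genera and to every simple normal crossings (snc) divisor for which it can hold.

\subsection{Main results}

Let $X\dashrightarrow X'$ be an ordinary flop of smooth projective varieties. Let $X\to Y$ be the flopping contraction, $\ell$ the extremal curve class and $\T$ the graph closure. Let $D=D_1+\dots+D_c$ be an snc divisor on $X$.

Fix a genus $g$, contact orders $\mu$ and a curve class $\theta$ on $Y$. Summing the virtual classes of stable logarithmic maps over all curve classes above $\theta$ gives a series $\Omega^{(X,D)}_{g,\mu,\theta}(q)$ in the extremal Novikov variable $q$; see Section~\ref{s:gen}. Its coefficients are homology classes which remember the induced stable map to $Y$ and the evaluations in the strata of $D$. Thus it determines all primary and ancestor invariants, with arbitrary insertions from the cohomology of the strata.

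\begin{thm}\label{t:main}
Let $D'$ be the proper transform of $D$.
\begin{enumerate}
\item Suppose that $D_i\cdot\ell=0$ for all $i$. Then $D'$ is snc, and for all $g,\mu,\theta$ in the stable range the series
\[
\T\,\Omega^{(X,D)}_{g,\mu,\theta}(q)\qquad\text{and}\qquad \Omega^{(X',D')}_{g,\mu,\theta}(q)
\]
are the expansions at $q=0$ and at $q=\infty$ of one rational function.
\item Suppose that $D_i\cdot\ell\neq0$ for some $i$ and that $D'$ is snc. Then $\T$ does not even preserve the three-point functions of genus zero with zero contact orders.
\end{enumerate}
\end{thm}

For smooth $D$ the logarithmic invariants are the relative ones \cite{AMW}. The main theorem of \cite{LLQW} is therefore contained in the case where $g=0$ and $D$ is empty or smooth.

The condition in (1) is numerical, and the strata of $D$ need not undergo ordinary flops. For example, the local model of a simple $\bp^r$ flop resolves the cone of square matrices of rank at most one. The divisor of trace zero matrices pulls back to $T^*\bp^r$. It contains the whole exceptional locus and undergoes a Mukai flop. For $r=1$ it does not change at all, but $\T$ acts on it by the reflection in a $(-2)$-curve.

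To treat such strata we work in a larger class. A flop is \emph{small} if both contractions are small in the sense of intersection cohomology (Definition~\ref{d:small}). Ordinary flops and all flops of smooth threefolds are examples.

\begin{thm}\label{t:small}
Let $X\to Y\leftarrow X'$ be a small flop. Let $D$ and $D'$ be snc divisors whose components are the pullbacks of the same Cartier divisors on $Y$. Then the series in Theorem~\ref{t:main}\,(1) are again the two expansions of one rational function.
\end{thm}

Descendants are not preserved by $\T$ \cite{LLW}. They correspond under a linear transformation that is independent of the genus and of $D$ (Corollary~\ref{c:desc}).

\subsection{Outline of the strategy}

The proof has three steps. It does not use a reduction to local models or the known genus zero case.

\begin{itemize}
\item[(i)] \emph{$\T$-invariance holds for the absolute invariants of a small flop, also equivariantly.}
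\end{itemize}
We embed $X$ and $X'$ as fixed divisors in a master space $W$ with a $\cc^*$ action. Its invariants are polynomial in the equivariant parameter $\lambda$. A generating function of these invariants satisfies a differential equation with constant coefficients, so it is a finite sum of exponential terms. By localization and a dimension count, two of the terms are the theories of $X$ and $X'$. Their exponents are conjugate on a double cover of the $\lambda$-line, and this gives the analytic continuation.

\begin{itemize}
\item[(ii)] \emph{$\T$-invariance holds for the absolute invariants of every stratum of $D$.}
\end{itemize}
Each stratum is a fixed locus in a product of conic bundles over $X$. That space undergoes a small flop, so (i) applies to it.

\begin{itemize}
\item[(iii)] \emph{$\T$-invariance for the strata implies $\T$-invariance for the pair.}
\end{itemize}
The logarithmic virtual class is the virtual pullback of a cycle on the stack of curves with line bundles and sections. We show that \emph{every} cycle on this stack is built from the virtual classes of the strata, by operations that preserve invariance.

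\begin{remark}
Master spaces come from \cite{Th,Wl}. They have been used to compare Gromov--Witten theories in \cite{GW,FL,Ir,GYY}. Our treatment of rational tails follows Givental \cite{Gi}; see also \cite{CGT}. The realization of a hypersurface as a fixed locus, used in (ii), is taken from Fan and Lee \cite{FL}. Relative and logarithmic invariants are determined by the absolute invariants of the strata, by theorems of Maulik--Pandharipande \cite{MP} and Maulik--Ranganathan \cite{MR}. In (iii) we need a form of this principle that uses only ancestors and is uniform in the extremal degree. We obtain it by excision rather than by degeneration.
\end{remark}

\subsection{Outline of the contents}

Section~\ref{s:not} contains the definitions. The differential equation is proved in Section~\ref{s:ode}, and the localization is carried out in Section~\ref{s:master}. Section~\ref{s:abs} proves (i) and (ii). Section~\ref{s:log} proves (iii) and Theorem~\ref{t:small}. In Section~\ref{s:end} we deduce Theorem~\ref{t:main} and discuss descendants.

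\section{Notations and basic facts}\label{s:not}

We work over $\cc$, with rational coefficients. A class in $H_{2k}$ is said to have \emph{dimension} $k$. A line bundle and its first Chern class are denoted by the same letter. For refined Gysin maps and their compatibility with cycle classes we refer to \cite{Fu}.

\subsection{Small flops}

\begin{defn}\label{d:small}
A \emph{small flop} is a diagram $X\xrightarrow{\rho}Y\xleftarrow{\rho'}X'$ of projective varieties, with $X$ and $X'$ smooth of dimension $N$. We require $\rho$ and $\rho'$ to be isomorphisms over a dense open set $Y^\circ$, and:
\begin{enumerate}
\item[(S1)] The preimage of $Y\setminus Y^\circ$ has codimension at least two in $X$ and $X'$. It has dimension less than $N$ in $X\times_YX$, $X\times_YX'$ and $X'\times_YX'$.
\item[(S2)] $K_X$ and $K_{X'}$ are the pullbacks of a line bundle $K$ on $Y$.
\item[(S3)] There is a $\rho$-ample line bundle $L$ on $X$ whose proper transform $L'$ has $\rho'$-ample inverse.
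\end{enumerate}
\end{defn}

We fix $L$ and an ample line bundle $H$ on $Y$. By (S1), the top homology group $H_{2N}(X\times_YX')$ is spanned by the graph closure $\T$.

For a proper Deligne--Mumford stack $Z$ over $Y$, convolution gives a map
\[
\T:H_*(Z\times_YX)\to H_*(Z\times_YX').
\]
Namely, we take the exterior product with $\T$, apply the refined Gysin map of the diagonal of $X$, and push forward. This commutes with proper pushforward, flat pullback, Gysin maps and cap products on $Z$. If $Z$ lies over $Y^n$, we also write $\T$ for the action on all $n$ factors.

\subsection{Boundary divisors}

A \emph{boundary} is a collection of effective Cartier divisors $Y_1,\dots,Y_c$ on $Y$ whose pullbacks $D_i\subset X$ are smooth and meet transversally, and likewise for $D_i'\subset X'$. Let $\sigma_i$ be the canonical section of $L_i=\oo(Y_i)$. The data $(H,L_i,\sigma_i)$ define a morphism
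\[
Y\to\cA:=B\Gm\times[\mathbb A^1/\Gm]^c,
\]
and the condition says that $X$ and $X'$ are smooth over $\cA$.

For $I\subset\{1,\dots,c\}$, let $\cA_I$, $Y_I$, $D_I$ and $D'_I$ be the loci where $\sigma_i=0$ for all $i\in I$. The refined pullback of $\T$ along $\cA_I\to\cA$ is a class $\T_I$ on $D_I\times_YD_I'$. If $Z$ lies over $Y_I$, then $\T$ acts on $H_*(Z\times_YX)$ by convolution with $\T_I$.

If $Z$ lies over $Y_I^2$, let
\[
\tr_X:H_*(Z\times_{Y^2}X^2)\to H_*(Z\times_{Y^2}Y)
\]
be the Gysin map of the diagonal of $D_I$, followed by pushforward.

\begin{lemma}\label{l:trace}
The transpose $\T_I^t$ is inverse to $\T_I$, and $\tr_{X'}\circ\T=\tr_X$.
\end{lemma}

\begin{proof}
By (S1), the $N$-dimensional classes $\T^t\circ\T$ and $\T\circ\T^t$ can be computed over $Y^\circ$. Hence they are the diagonals. Refined pullback along $\cA_I\to\cA$ respects composition and transposition, which gives the first claim. The operation $\tr_{X'}\circ\T$ is contraction against $\T_I^t\circ\T_I$, which gives the second.
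\end{proof}

\subsection{Generating functions}\label{s:gen}

Fix $g$, $n$ and $\theta\in H_2(Y)$ in the \emph{stable range}: $\theta\ne0$ or $2g-2+n>0$. Put $M=\mbar_{g,n}(Y,\theta)$. For a smooth projective variety $U$ over $Y$ and a class $\beta$ above $\theta$, stabilization and evaluation give a proper map
\[
p:\mbar_{g,n}(U,\beta)\to M\times_{Y^n}U^n.
\]
The absolute generating function is
\[
\Omega^X_{g,n,\theta}(q)=\sum_{\beta\mapsto\theta}q^{L\cdot\beta}\,p_*[\mbar_{g,n}(X,\beta)]^{\vir}.
\]
By (S2), all its coefficients have the same dimension
\[
\vd=(N-3)(1-g)+n-K\cdot\theta.
\]
The series $\Omega^{D_I}_{g,n,\theta}$ is defined in the same way, using stable maps to $Y_I$ in place of $M$.

Let $\mu=(\mu_{ij})$ be non-negative contact orders of the $j$-th marking with $D_i$, and put $J_j=\{i\mid\mu_{ij}>0\}$. Let $M_J\subset M$ be the closed substack where the $j$-th marking maps to $Y_{J_j}$ for all $j$. Using the stable logarithmic maps of \cite{AC,Ch,GS}, define
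\[
\Omega^{(X,D)}_{g,\mu,\theta}(q)=\sum_{\beta\mapsto\theta}q^{L\cdot\beta}\,p_*[\mbar^{\log}_{g,\mu}(X,D,\beta)]^{\vir}
\in H_*(M_J\times_{Y^n}X^n)(\!(q)\!).
\]
On $X'$ we use the weights $q^{L'\cdot\beta}$. By (S3), this gives Laurent series in $q^{-1}$. We often omit the subscripts.

\subsection{Definition of $\T$-invariance}\label{s:def}

Let $V$ be a finite dimensional vector space, and let $a\in V(\!(q)\!)$ and $b\in V(\!(q^{-1})\!)$. We write $a\doteq b$ if $a$ and $b$ are expansions of the same element of $V\otimes\qq(q)$. This relation is compatible with linear maps and tensor products. It is unaffected by the substitution $q\mapsto q^m$, so we may replace $L$ by a power.

By \emph{$\T$-invariance} we mean the relation $\T\Omega\doteq\Omega'$ between corresponding series on the two sides. By Lemma~\ref{l:trace}, it identifies the invariants with insertions $a_j\in H^*(D_{J_j})$ and those with insertions $\T_{J_j}(a_j)$. One may also insert any cohomology class of $M$, in particular any ancestor class.

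Sections~\ref{s:ode}, \ref{s:master} and \ref{s:total} will also be applied when an auxiliary torus $T'=\cc^*$ acts on the flop and on the chosen line bundles. In that case each $T'$-space $Z$ is replaced by $Z\times_{T'}(\cc^{m+1}\setminus0)$, with $m$ large enough to compute equivariant homology in dimension $\vd$. Stable maps, virtual classes and dimensions of classes are then taken relative to $\bp^m$. The arguments are the same, so we suppress this from the notation.

\section{A differential equation for Gromov--Witten cycles}\label{s:ode}

\subsection{Statement}

Let $W$ be a smooth projective variety with an action of $T=\cc^*$ and a $T$-invariant morphism to $Y$. Let $\lambda$ be the equivariant parameter. Fix $\alpha\in H^2_T(W)$ and a $\qq$-divisor $\omega$ that is ample over $Y$. Put $R=\qq[\lambda](\!(Q)\!)$. Throughout, powers of $Q$ are allowed the same denominator as $\omega$.

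Write $M_k=\mbar_{g,n+k}(Y,\theta)$. On the universal curve $M_1\to M$ consider the class
\[
\eta=c_1(\omega_{\log})+3H.
\]
It has positive degree on every component of every fiber, and total degree $d=2g-2+n+3H\cdot\theta$. Pull it back to the universal curve $\pi$ over $\mbar_{g,n}(W,\beta)$, and put $\kappa=\pi_*(\eta\cdot\alpha)$. Define
\[
G(s)=\sum_{\beta\mapsto\theta}Q^{\omega\cdot\beta}\,p_*\big(e^{s\kappa}\cap[\mbar_{g,n}(W,\beta)]^{\vir}\big)
\in H^T_*(M\times_{Y^n}W^n)(\!(Q)\!)[\![s]\!].
\]

\begin{prop}\label{p:ode}
There is a monic polynomial $P\in R[w]$ with $P(\partial_s)G=0$.
\end{prop}

\subsection{The algebra of extra markings}

Let $\mathsf A=\bigoplus_kH^{2k}(M_k)^{S_k}$. We multiply classes on $M_k$ and $M_{k'}$ by pulling back to $M_{k+k'}$ and symmetrizing. This makes $\mathsf A$ a commutative graded algebra. For $a\in H^{2k}(M_k)$ put
\[
\Phi(a)=\sum_{\beta\mapsto\theta}Q^{\omega\cdot\beta}\,p_*\Big(a\prod_{j=1}^k\ev_{n+j}^*\alpha\cap[\mbar_{g,n+k}(W,\beta)]^{\vir}\Big),
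\]
where $p$ also forgets the $k$ extra markings. This depends only on the symmetrization of $a$. We extend $\Phi$ linearly to $\mathsf A\otimes R$.

For $i\ge1$, let $M_1\to M_i$ be the regular embedding obtained by doubling the last marking $i-1$ times. Its image parametrizes curves with a \emph{comb}, that is, a chain of $i-1$ contracted rational components, each with three special points, carrying the $i$ extra markings. Let $\delta_i\in\mathsf A$ be the symmetrized pushforward of $\eta$ along this embedding. For a polynomial $\phi=\sum_{i\ge1}c_iw^i\in wR[w]$ put $\delta_\phi=\sum c_i\delta_i$. Virtual classes are compatible with forgetting markings, so
\begin{equation}\label{e:taylor}
G(s)=\sum_k\Phi(\delta_1^k)\,s^k/k!.
\end{equation}

Let $C$ be the domain of a point of $M$. The irreducible components of the fiber of $M_k\to M$ correspond to the ways of assigning the $k$ markings to components $v$ of $C$. Send $a\in H^{2k}(M_k)$ to the sum of its degrees on these components, weighted by the monomials $w_{v_1}\cdots w_{v_k}$. This defines a homomorphism $\mathsf A\to\qq[w_v]$, and
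\begin{equation}\label{e:power}
\delta_i\mapsto\sum_v\deg(\eta|_v)\,w_v^i.
\end{equation}
The right side is the $i$-th power sum of a list of $d$ variables, in which $w_v$ is repeated $\deg(\eta|_v)$ times. Let $\mathsf I\subset\mathsf A$ be the intersection of the kernels, over all points of $M$.

\begin{lemma}\label{l:nilp}
$\mathsf I^{2\dim M+1}=0$.
\end{lemma}

\begin{proof}
A homogeneous element of $\mathsf I$ restricts to zero on every fiber of $M_k\to M$, because it is a symmetric class of top degree there. The same then holds for its pullback to any $M_{k'}$. So this pullback lies in the first step of the Leray filtration of $M_{k'}\to M$. That filtration is multiplicative and vanishes beyond step $2\dim M$.
\end{proof}

Let $U$ be quantum multiplication by $\alpha$ on $H_T^*(W)(\!(Q)\!)$, defined using only the curves contracted in $Y$. This module is finite free over $R$. Let $\chi\in R[w]$ be the characteristic polynomial of $U$.

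\begin{lemma}\label{l:CH}
For every $a\in\mathsf A\otimes R$ there is an $m$ such that $\Phi(a\,b\,\delta_\phi)=0$ for all $b\in R[\delta_1,\dots,\delta_d]$ and all $\phi\in w\chi^mR[w]$.
\end{lemma}

\begin{proof}
We may assume that $a\in H^{2k}(M_k)$ and that $b$ is a monomial. Take $m=k+d(\dim M+2)$. Call the extra markings of $a$ and $b$ \emph{old}.

When the old markings are added, the comb locus of $\delta_i$ pulls back to a sum of strata. These are indexed by the distributions of the old markings among the main curve and the components of the comb. Group the strata according to the ordered list $O_1,\dots,O_u$ of the non-empty sets of old markings that lie on components of the comb. All strata in one group, for all $i$, are the same product of moduli spaces. The restriction of $ab\eta$ to this product does not depend on $i$ or on the positions of the other components of the comb.

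Apply the splitting axiom for $W$. A component of the comb without old markings acts by $U$. The component carrying $O_j$ acts by an operator $U_j$ with coefficients in $H^*(\mbar_{0,3+|O_j|})$. The class inserted on the main curve is therefore
\[
\sum_ic_i\sum_{i_0+\dots+i_u+u=i-1}U^{i_0}U_1U^{i_1}\cdots U_uU^{i_u}\,\alpha.
\]
Let $\mathbf U$ be the block matrix of size $u+1$ with $U$ on the diagonal and $U_1,\dots,U_u$ just above it. The operator in the formula is the upper right entry of $(\phi/w)(\mathbf U)$. Since $\chi(\mathbf U)$ is strictly upper triangular, this entry vanishes when $u<m$.

If $u\ge m$, at least $\dim M+2$ factors of $b$ have a marking on the comb. Each of these factors is divisible by the class $\eta$ of that marking. On the stratum, all these classes equal the class $\eta$ of the attaching point. Since $\eta^{\dim M+2}=0$ on $M_1$, this group also contributes zero.
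\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ode}]
Given $a$, choose $m$ as in Lemma~\ref{l:CH}. Write $R[w_1,\dots,w_d]^{S_d}=R[p_1,\dots,p_d]$, where the $p_i$ are the power sums. Let $\mathfrak a$ be the ideal of this ring generated by the sums $\sum_j\phi(w_j)$ with $\phi\in w\chi^mR[w]$.

All power sums of the elements $z_j=w_j\chi(w_j)^m$ lie in $\mathfrak a$. Hence their elementary symmetric functions do too, and $z_j^d\in\mathfrak aR[w_1,\dots,w_d]$. The quotient by the last ideal is thus finite over $R$. After averaging over $S_d$, we find a monic polynomial $P_a$ with $P_a(p_1)\in\mathfrak a$.

By \eqref{e:power}, it follows that
\[
P_a(\delta_1)=\sum_\phi b_\phi\,\delta_\phi+\nu_a,
\]
with $b_\phi\in R[\delta_1,\dots,\delta_d]$, $\phi\in w\chi^mR[w]$ and $\nu_a\in\mathsf I\otimes R$. Lemma~\ref{l:CH} gives
\[
\Phi\big(aP_a(\delta_1)\delta_1^k\big)=\Phi\big(a\nu_a\delta_1^k\big)\qquad\text{for all }k\ge0.
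\]
Put $a_0=1$ and $a_{j+1}=a_j\nu_{a_j}$. By Lemma~\ref{l:nilp}, $a_l=0$ for some $l$. Then $P=P_{a_0}\cdots P_{a_{l-1}}$ satisfies $\Phi(P(\delta_1)\delta_1^k)=0$ for all $k$. By \eqref{e:taylor}, this is the assertion.
\end{proof}

\section{Invariants of the master space in terms of those of $X$ and $X'$}\label{s:master}

\subsection{The master space}

\begin{lemma}\label{l:W}
Given a small flop, replace $L$ by a suitable power. Then there are $W$ and $\omega$ as in Section~\ref{s:ode} with the following properties.
\begin{enumerate}
\item $X$ and $X'$ are disjoint divisors in $W$, fixed pointwise by $T$. Their equivariant normal bundles have classes $L+\lambda$ and $-L'-\lambda$.
\item Over $Y^\circ$ we have $W=\bp(L\oplus\oo)$, and $X$, $X'$ are the two fixed sections.
\item $\omega-X-X'$ is supported over $Y\setminus Y^\circ$ and is disjoint from $X\cup X'$.
\end{enumerate}
\end{lemma}

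\begin{proof}
By (S1), we have $\mathscr R_k:=\rho_*L^k=\rho'_*L'^k$ for all $k\in\mathbb Z$. By (S3), we may assume that $\bigoplus_{k\ge0}\mathscr R_k$ and $\bigoplus_{k\le0}\mathscr R_k$ are generated over $\mathscr R_0$ by $\mathscr R_1$ and $\mathscr R_{-1}$ respectively. Put
\[
W_0=\operatorname{Proj}_Y\bigoplus_{m\ge0}\ \bigoplus_{|k|\le m}\mathscr R_k,
\]
with $T$ acting through the grading by $k$.

Invert a local section $f$ of $\mathscr R_1$, placed in degree $m=1$. The resulting chart has coordinate ring $\bigoplus_{j\ge0}\Gamma(X_f,L^{-j})$. These charts glue to the total space of $L$ over $X$. In the same way, $\mathscr R_{-1}$ gives the total space of $L'^{-1}$ over $X'$. The two zero sections are disjoint. Their sum is the divisor of the degree one element $1\in\mathscr R_0$, so it is ample over $Y$. Over $Y^\circ$ the two total spaces cover $W_0$.

Let $W\to W_0$ be an equivariant resolution by blow-ups over the singular locus. There is an exceptional divisor $E$ such that $-E$ is ample over $W_0$. Take $\omega=X+X'-\varepsilon E$ with $\varepsilon>0$ small and rational.
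\end{proof}

\subsection{Localization}

From now on $\alpha=[X]+[X']$. Apply to $G(s)$ the Gysin map of $X'\subset W$ in each of the $n$ factors. Since $T$ acts trivially on $M\times_{Y^n}X'^n$, we may treat $\lambda$ as a scalar and keep only the classes of dimension $\vd$. The result is a series
\[
\bar G(s)\in V\otimes R[\![s]\!],\qquad V=H_{2\vd}(M\times_{Y^n}X'^n),
\]
and it still satisfies $P(\partial_s)\bar G=0$.

Let $\Lambda=\qq[\lambda^{\pm1}](\!(Q)\!)$. For $k\in\mathbb Z$ put
\[
E_k=e^{k\lambda s}\,\qq[\lambda^{\pm1},s](\!(Q)\!)\subset\Lambda[\![s]\!].
\]
These are $\Lambda[\partial_s]$-submodules. Their sum is direct, as one sees on each coefficient of $Q$. Define elements of $\Lambda$ by
\[
\Delta_\pm=\pm\lambda\sqrt{1+4Q^2/\lambda^2},\qquad
x_\pm=\tfrac12(\Delta_\pm+\lambda),\qquad y_\pm=\tfrac12(\Delta_\pm-\lambda).
\]

\begin{prop}\label{p:loc}
We have $\bar G=\sum_{k=-d}^dG_k$ with $G_k\in V\otimes E_k$, and
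\begin{align*}
G_d&=e^{d\Delta_+s}\,\Delta_+^{g-1}y_+^n\ \T\Omega^X(Q/x_+),\\
G_{-d}&=e^{d\Delta_-s}\,\Delta_-^{g-1}y_-^n\ \Omega^{X'}(Q/x_-).
\end{align*}
\end{prop}

\begin{proof}
We use virtual localization \cite{GP}; see \cite{MM} for actions with non-isolated orbits.

\emph{Step 1: the fixed loci.} Call a component of a $T$-fixed stable map \emph{principal} if it survives in the stabilized map to $Y$. A component on which $T$ acts non-trivially is rational, is contracted in $Y$, and has at most two special points. Hence principal components map into $W^T$.

The weight of $\alpha$ is $\lambda$ on $X$, is $-\lambda$ on $X'$, and is zero on the rest of $W^T$. So on each connected fixed locus, $\kappa$ is $k\lambda$ plus a nilpotent class. Here $k$ is the $\eta$-degree of the principal components in $X$ minus that of those in $X'$. This gives the decomposition. Moreover, $G_d$ is the contribution of the maps whose principal components all lie in $X$.

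For such a map, a \emph{vertex} is a maximal connected subcurve that maps into $X$ and contains a principal component. The rest of the curve consists of rational trees contracted in $Y$. There are three kinds:
\begin{itemize}
\item \emph{tails}, with one attaching node and no marking;
\item \emph{legs}, with one attaching node and one marking;
\item \emph{bridges}, with two attaching nodes and no marking.
\end{itemize}
A marking on a vertex counts as a trivial leg. Let $n_v$ be the number of legs and ends of bridges at a vertex $v$. Then $(g_v,n_v,\theta_v)$ is in the stable range.

The smoothing of an attaching node has non-zero weight. The fixed loci are therefore, up to automorphisms, fiber products over $X$ of spaces of vertices and spaces of trees. Their obstruction theories split by the normalization sequence. An attaching node contributes $(L+\lambda)/(-\psi_\bullet-z)$, where $\psi_\bullet$ and $z$ are the cotangent classes of the tree and of the vertex. We expand this in powers of $z$. Also
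\[
\kappa=d\lambda+\sum_v\pi_{v*}(\eta L)+\sum_{\text{trees}}(\alpha\cdot\gamma)\,\eta,
\]
where $\gamma$ is the class of the tree and the last $\eta$ is taken at its attaching point.

Sum over all trees of each kind, and push forward by evaluation. We obtain power series in the variables $z$ and $s\eta$ over $\Lambda$. Their coefficients lie in
\[
H^*(X)\ \text{ for tails},\quad H_*(X\times_YX')\ \text{ for legs},\quad H_*(X\times_YX)\ \text{ for bridges}.
\]
Denote the tail series by $t(z)$. It has positive order in $Q$.

Thus $e^{-d\lambda s}G_d$ is the part of dimension $\vd$ of a sum over graphs whose edges are the bridges. A vertex of class $\beta$ contributes
\[
Q^{L\cdot\beta}\lambda^{g_v-1-L\cdot\beta}(1+\cdots)\,\langle f_1,\dots,f_{n_v}\rangle_t.
\]
The dots stand for classes of positive degree on $\mbar_{g_v,n_v}(X,\beta)$. The series $f_i(z)$ come from the legs and bridges, and
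\[
\langle f_1,\dots,f_{n_v}\rangle_t=\sum_{k\ge0}\frac1{k!}\,\pi_{k*}\Big(\prod_if_i(\psi_i)\prod_{j=1}^kt(\psi_{n_v+j})\cap[\mbar_{g_v,n_v+k}(X,\beta)]^{\vir}\Big),
\]
where $\pi_k$ forgets the last $k$ markings.

\emph{Step 2: tails of low degree.} Give $z$, $\eta$ and divisor classes degree one, and treat $\lambda,Q,s$ as scalars. A tail of degree $j$ changes the dimension by $1-j$.

Let $\tau=\tau_0+\tau_1$ be an element of $H^*(X)[\eta]$ of degree at most one, with scalar coefficients of positive order in $Q$. Write $[\ \cdot\ ]_+$ for the part with non-negative powers of $z$. Then
\[
\langle f_1,\dots\rangle_t=e^{\deg\tau_1}\big\langle[e^{\tau/z}f_1]_+,\dots\big\rangle_{\tilde t},\qquad\tilde t=[e^{\tau/z}t]_+-\tau,
\]
where $\deg\tau_1$ is the degree on the vertex curve. Indeed, if we replace $\tau$ by $\epsilon\tau$, the derivative of the right side in $\epsilon$ vanishes by the string and divisor equations. The divisor equation applies to $\eta$, as it does to any divisor class on the universal curve over $\mbar_{g_v,n_v}(X,\beta)$.

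By $Q$-adic iteration, there is a unique $\tau$ for which $\tilde t(0)$ has no terms of degree at most one. Then $\tilde t=az+t'$, where $a$ is a scalar and $t'$ has only terms of degree at least two. The dilaton equation gives
\[
\langle\ \cdots\rangle_{\tilde t}=(1-a)^{2-2g_v-n_v}\langle\ \cdots\rangle_{t'/(1-a)}.
\]
Every remaining tail lowers the dimension.

\emph{Step 3: the dimension count.} By (S1), the classes of legs and bridges have dimension at most $N$. By (S2), a graph with $m$ bridges therefore contributes only in dimensions at most
\[
\sum_v\big((N-3)(1-g_v)+n_v-K\cdot\theta_v\big)-Nm=\vd-m.
\]
So only the graph with one vertex and no bridge contributes to $G_d$. In its contribution we may drop $t'$ and all classes of positive degree. We may also replace each leg by its part of dimension $N$, which is $b\T$ for a scalar $b$.

By (S1), the elements $\tau$, $a$ and $b$ are determined by restriction to $Y^\circ$. There $W=\bp(L\oplus\oo)$. So the tree series are obtained from those of $\bp^1\to\mathrm{pt}$ at $s=0$ by the substitutions $\lambda\mapsto\lambda+L$ and $Q\mapsto Qe^{s\eta}$. Hence $a$, $b$ and $u=\tau_0$ are universal elements of $\Lambda$, and
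\[
\tau_1=(\partial_\lambda u)L+(Q\partial_Qu)s\eta.
\]
We conclude that
\begin{equation}\label{e:Gd}
G_d=e^{d(\lambda+Q\partial_Qu)s}\,\lambda^{g-1}(1-a)^{2-2g-n}b^n\ \T\Omega^X\big(Q\lambda^{-1}e^{\partial_\lambda u}\big).
\end{equation}

\emph{Step 4: the scalars.} Take $X$, $X'$ and $Y$ to be points, so that $W=\bp^1$. The equivariant quantum ring is generated by $x=[X]$ and $y=[X']$, with relations $x-y=\lambda$ and $xy=Q^2$. Its two idempotents have square norms $1/\Delta_\pm$, and $\alpha=x+y$ acts on them by $\Delta_\pm$.

Here $V$ is spanned by the fundamental class of $\mbar_{g,n}$. So only the degree zero part of the Gromov--Witten classes of $\bp^1$ enters \eqref{e:taylor}, and this part is determined by the quantum ring. We get
\[
\bar G=\sum_\pm e^{d\Delta_\pm s}\Delta_\pm^{g-1}y_\pm^n\,[\mbar_{g,n}].
\]
Comparison with \eqref{e:Gd} for $(g,n)=(2,0)$ and $(1,1)$ gives
\[
\lambda+Q\partial_Qu=\Delta_+,\qquad\lambda(1-a)^{-2}=\Delta_+,\qquad b/(1-a)=y_+.
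\]
The first equation implies
\[
Q\partial_Q\partial_\lambda u=\lambda/\Delta_+-1=Q\partial_Q\log(\lambda/x_+).
\]
Both $\partial_\lambda u$ and $\log(\lambda/x_+)$ vanish at $Q=0$, so $e^{\partial_\lambda u}=\lambda/x_+$. This proves the formula for $G_d$.

For $G_{-d}$ the same steps apply, with vertices in $X'$ and normal bundle $-L'-\lambda$. The part of dimension $N$ of a leg is now a multiple of the diagonal of $X'$. The scalars are read off from the other term for $\bp^1$. In particular the new series $u$ satisfies $-\lambda+Q\partial_Qu=\Delta_-$, so $e^{\partial_\lambda u}=-y_-/\lambda$. The argument of $\Omega^{X'}$ is $-\lambda Q^{-1}e^{\partial_\lambda u}=y_-/Q=Q/x_-$.
\end{proof}

\section{$\T$-invariance for absolute invariants}\label{s:abs}

\subsection{The total space}\label{s:total}

\begin{thm}\label{t:abs}
For every small flop, $\T\Omega^X_{g,n,\theta}\doteq\Omega^{X'}_{g,n,\theta}$. The same holds $T'$-equivariantly.
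\end{thm}

\begin{proof}
Let $\tilde R=R[x]/(x^2-\lambda x-Q^2)$, and put $y=x-\lambda$ and $\Delta=x+y$. There are two $R$-algebra homomorphisms $\iota_\pm:\tilde R\to\Lambda$, given by $x\mapsto x_\pm$. Factor the polynomial of Proposition~\ref{p:ode} over $\tilde R$ as
\[
P(w)=(w-d\Delta)^mP_1(w),\qquad P_1(d\Delta)\ne0.
\]
The series $\iota_\pm\big(P_1(\partial_s)\bar G\big)$ is killed by $(\partial_s-d\Delta_\pm)^m$. So it is $e^{d\Delta_\pm s}$ times a polynomial in $s$, and it lies in $V\otimes E_{\pm d}$. Since the sum of the $E_k$ is direct, Proposition~\ref{p:loc} shows that it equals $\iota_\pm\big(P_1(d\Delta)\big)G_{\pm d}$. Put
\[
A=\Delta\cdot\big(P_1(\partial_s)\bar G\big)(0)\in V\otimes\tilde R,\qquad B=P_1(d\Delta)\Delta^gy^n\in\tilde R.
\]
Setting $s=0$, we obtain
\begin{equation}\label{e:AB}
\iota_+A=\iota_+B\cdot\T\Omega^X(Q/x_+),\qquad\iota_-A=\iota_-B\cdot\Omega^{X'}(Q/x_-).
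\end{equation}

Since $xy=Q^2$, every element of $\tilde R$ is uniquely a series in the monomials $Q^kx^i$ with $i\ge0$ and $Q^ky^j$ with $j>0$. The exponents $k$ are bounded below, and each occurs finitely often. Give $Q,x,y$ weight one, and put $q=Q/x=y/Q$. The part of weight $w$ of such a series is then $Q^w$ times a Laurent \emph{polynomial} in $q$. Denote these polynomials for $A$ and $B$ by $A_w$ and $B_w$.

We have $\Lambda=\qq[x_+^{\pm1}](\!(Q)\!)$. In this presentation, $\iota_+$ sends the monomials above to distinct monomials of the same weight. Thus $\iota_+$ is injective, and hence $B\neq0$. The series $\Omega^X(Q/x_+)$ has weight zero, so the first equation of \eqref{e:AB} gives
\[
A_w(q)=B_w(q)\,\T\Omega^X(q)\qquad\text{for every }w.
\]
Likewise, the presentation $\Lambda=\qq[y_-^{\pm1}](\!(Q)\!)$ and the second equation give $A_w(q)=B_w(q)\,\Omega^{X'}(q)$. Choose $w$ with $B_w\ne0$. Then both series are expansions of $A_w/B_w$.
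\end{proof}

\subsection{The strata}

\begin{thm}\label{t:strata}
For every small flop with a boundary and every $I$, we have $\T_I\,\Omega^{D_I}_{g,n,\theta}\doteq\Omega^{D'_I}_{g,n,\theta}$.
\end{thm}

\begin{proof}
Let $\hat Y\to Y$ be the fiber product, over $i\in I$, of the conic bundles
\[
\{t_1t_2=\sigma_it_0^2\}\subset\bp_Y(\oo\oplus\oo\oplus L_i).
\]
Let $T'$ act on each of them with weights $(0,1,-1)$. Put $\hat X=X\times_Y\hat Y$ and $\hat X'=X'\times_Y\hat Y$. The corresponding product of conic bundles over $\cA$ is a smooth stack, and $\hat X$, $\hat X'$ are smooth over it. So they are smooth varieties.

The morphism $\hat Y\to Y$ is flat and Gorenstein, so (S1), (S2) and (S3) are preserved. Thus $\hat X\to\hat Y\leftarrow\hat X'$ is a $T'$-equivariant small flop. Its graph closure is the flat pullback of $\T$. Theorem~\ref{t:abs} applies to it.

The locus where all $t_1$ and $t_2$ vanish is a copy of $Y_I$ in $\hat Y$. Its preimages are $D_I$ and $D_I'$. Their normal bundles are pulled back from the bundle $\mathcal N=\bigoplus_{i\in I}(\oo\oplus L_i)$ on $Y_I$, with weights $\pm1$. This copy of $Y_I$ is the fixed locus of the open set where all $t_0\neq0$. That open set is affine over $Y$, so it contains no complete one-dimensional orbit closure. Hence the stable maps to $Y_I$ form an open and closed part of the $T'$-fixed stable maps to $\hat Y$.

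Localize the relation of Theorem~\ref{t:abs} and take its component on this part of the fixed locus. By virtual localization we get
\[
\frac{\T_I\,\Omega^{D_I}}{e_{T'}(R\pi_*\mathcal N)}\doteq\frac{\Omega^{D_I'}}{e_{T'}(R\pi_*\mathcal N)}.
\]
Contracting rational trees does not change $R\pi_*\mathcal N$. So the two denominators are the same invertible class, pulled back from the space of stable maps to $Y_I$, and we may cancel it.
\end{proof}

\section{$\T$-invariance between absolute and logarithmic invariants}\label{s:log}

\subsection{Cycles on the stack of maps to $\cA$}

Choose $m$ such that all $mH\pm L_i$ are ample on $Y$. Let $\fM$ be the stack of prestable $n$-pointed curves of genus $g$ with a map to $\cA$, that is, with data $(H,L_i,\sigma_i)$. We fix the total degree of $H$ and impose two open conditions:
\begin{itemize}
\item $\omega_{\log}\otimes H^3$ is ample;
\item on each component, $\deg H\ge0$ and $|\deg L_i|\le m\deg H$.
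\end{itemize}
Because the curves are polarized, $\fM$ is a quotient of a quasi-projective scheme by a linear group. There is a natural map $M\to\fM$. Let $\fM_J\subset\fM$ be the closed substack where the $j$-th marking maps to $\cA_{J_j}$ for all $j$. We use the Chow groups of \cite{EG1,Kr} and the virtual pullbacks of \cite{Ma}.

Let $\fC$ be the stack of contractions $\tilde C\to C$ of prestable pointed curves of genus $g$; compare \cite{AW}. After adding markings, the map sending a contraction to $C$ is locally a stabilization morphism. It is therefore flat \cite{Be}, of relative dimension zero. The locus $\tilde C=C$ is dense in each of its fibers, since every additional node lowers the dimension by one. For a stack $B$ over $\fM$, write $\fC(B)$ for the base change.

Stabilization in $Y$ defines a map
\[
u:\mbar_{g,n}(X,\beta)\to\fC(\fM).
\]
Since $X\to\cA$ is smooth, $u$ has the relative perfect obstruction theory $(R\pi_*T_{X/\cA})^\vee$.

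Let $B$ be projective over $\fM$, let $M_B=M\times_\fM B$, and let $\xi\in A_*(B)$. Denote by $\tilde\xi$ the flat pullback of $\xi$ to $\fC(B)$, and put
\[
\Omega^X(\xi)=\sum_{\beta\mapsto\theta}q^{L\cdot\beta}\,p_*u^!\tilde\xi\in H_*(M_B\times_{Y^n}X^n)(\!(q)\!).
\]
We call $\xi$ \emph{invariant} if $\T\Omega^X(\xi)\doteq\Omega^{X'}(\xi)$ for all $\theta$.

\subsection{Operations preserving invariance}

Let $\fM(\cA_I)\subset\fM$ be the substack of maps to $\cA_I$. Over the smooth stack of curves with line bundles, it has the obstruction theory $(\bigoplus_{i\notin I}R\pi_*L_i)^\vee$. This gives it a virtual class.

We also need gluing. Let $\Gamma$ be a dual graph with a set $I_e$ for each edge $e$. For each vertex $v$, let $B_v$ be a closed substack of the corresponding stack $\fM_v$, on which the half-edges of each $e$ map to $\cA_{I_e}$. Let $B_\Gamma$ be the base change of $\prod B_v$ along the diagonals of the smooth stacks $\cA_{I_e}$. It is finite over $\fM$. The \emph{gluing} of classes $\xi_v\in A_*(B_v)$ is the Gysin pullback of $\prod\xi_v$ to $B_\Gamma$.

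\begin{lemma}\label{l:ops}\mbox{}
\begin{enumerate}
\item The classes $[\fM(\cA_I)]^{\vir}$ are invariant.
\item Invariance is preserved by pushforward and by flat pullback along projective morphisms. It is also preserved by Chern classes, and by refined intersection with the zero locus of a section of a line bundle.
\item The gluing of invariant classes is invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the morphisms $D_I\to\cA_I\to B\Gm^{c+1}$. Their tangent triangles give compatible obstruction theories, and $R\pi_*L_i$ is unchanged by contractions. By functoriality of virtual pullback, $\Omega^X([\fM(\cA_I)]^{\vir})=\Omega^{D_I}$. Now apply Theorem~\ref{t:strata}.

(2) These operations commute with flat pullback to $\fC$, with $u^!$ and $p_*$, and with $\T$. They do not depend on $q$.

(3) Contract the vertex curves separately. This gives a finite morphism from the base change of $\prod\fC_v$ over $B_\Gamma$ to $\fC(B_\Gamma)$. Both sides are flat over $B_\Gamma$, and the morphism is an isomorphism on an open set that is dense in every fiber. So it pushes the flat pullback of any class on $B_\Gamma$ forward to the flat pullback of that class.

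After this base change, a stable map to $X$ is a collection of vertex maps that agree at the nodes. The normalization sequence compares the obstruction theories, as in the proof of the splitting axiom \cite{Be}. A node with $I_e=I$ contributes $T_{X/\cA}|_{D_I}=T_{D_I/\cA_I}$. This is the normal bundle of the first map in
\[
D_I\to D_I\times_{\cA_I}D_I\to D_I\times D_I.
\]
The second map is a base change of the diagonal of $\cA_I$, so its Gysin map is the one used in the gluing. Together they give the Gysin map of the diagonal of $D_I$.

Hence $\Omega^X$ of the glued class is obtained from $\prod_v\Omega^X(\xi_v)$ by applying $\tr_X$ at each edge and summing over the finitely many splittings of $\theta$. The same holds for $X'$. Lemma~\ref{l:trace} finishes the proof.
\end{proof}

\subsection{All cycles are invariant}

\begin{prop}\label{p:all}
Every class in $A_*(\fM_J)$ is invariant.
\end{prop}

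\begin{proof}
\emph{Step 1: a stratification.} Consider a point of $\fM_J$. For a component $v$, let $I_v$ be the set of $i$ such that $\sigma_i$ vanishes identically on $v$. For a marking or half-edge $h$, let $I_h$ be the set of $i$ such that $\sigma_i(h)=0$. The \emph{type} $\Gamma$ of the point consists of the dual graph, the multidegrees and these sets. Only finitely many types occur. The \emph{depth} is the triple
\[
\Big(\#\text{nodes},\ \sum_v|I_v|,\ \sum_h|I_h|\Big),
\]
ordered lexicographically. The points of depth at least a given value form a closed substack.

Fix a type $\Gamma$. In the part of $\fM_v(\cA_{I_v})$ with the given degrees, let $B_v$ be cut out by the equations $\sigma_i(h)=0$ for $i\in I_h\setminus I_v$. Let $\xi_v$ be the corresponding refined intersection with $[\fM_v(\cA_{I_v})]^{\vir}$. Let $\xi_\Gamma\in A_*(B_\Gamma)$ be the gluing of the $\xi_v$. It is invariant by Lemma~\ref{l:ops}.

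Let $\Sigma_\Gamma\subset B_\Gamma$ be the open substack where the vertex curves are smooth and the sets $I_v$, $I_h$ are exactly the given ones. Its complement maps to points of greater depth. The $\Sigma_\Gamma$ of one depth map finitely and surjectively onto the locus of that depth, so they surject on its rational Chow groups. By excision and descending induction on the depth, it suffices to prove the following claim:
\begin{quote}
Every class on $\Sigma_\Gamma$ is the restriction of an invariant class on $B_\Gamma$.
\end{quote}

\emph{Step 2: the structure of $\Sigma_\Gamma$.} Let $\fS$ be the product, over $v$, of the stacks of pointed curves with the line bundles $H$ and $L_i$ for $i\in I_v$. We impose the same open conditions as before. Then $\fS$ is a smooth quotient stack, and $B_\Gamma$ maps to it. Let $\fS^\circ$ be the locus of smooth curves.

On a smooth curve, a line bundle with a non-zero section is the same as an effective divisor. So where the curve is smooth and no further section vanishes identically, $\fM_v(\cA_{I_v})$ is a product of relative symmetric powers. It is smooth of the expected dimension there, and the equations $\sigma_i(h)=0$ are transverse.

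For $i\notin I_v$, let $Z_{v,i}$ be the sum of the points $h$ at $v$ with $i\in I_h$. The residual divisors $\operatorname{div}(\sigma_i)-Z_{v,i}$ are parametrized by a fiber product $\fT\to\fS^\circ$ of symmetric powers. The stack $\Sigma_\Gamma$ is a torsor under a split torus over an open substack of $\fT$; the torsor records how the line bundles are glued at the nodes. It follows that $\xi_\Gamma$ restricts to $[\Sigma_\Gamma]$, and that the flat pullback $A_*(\fT)\to A_*(\Sigma_\Gamma)$ is surjective.

\emph{Step 3: extension of classes.} Let $\fS'\to\fS$ be the iterated universal curve which adds one marking $o$ for each point of each residual divisor. It is a smooth stack, flat and projective over $\fS$. Over $\fS^\circ$, let $O_{v,i}$ be the sum of the images of the new markings belonging to $(v,i)$. These divisors define a proper surjection
\[
\epsilon:\fS'|_{\fS^\circ}\to\fT.
\]
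Thus every class on $\fT$ has the form $\epsilon_*(\zeta|_{\fS^\circ})$ with $\zeta\in A^*(\fS')$. By equivariant Riemann--Roch \cite{EG2}, $\zeta$ is a polynomial in Chern classes of vector bundles.

The graph of $\epsilon$ in $\fS'\times_\fS\fT$ is the zero scheme of the canonical section of the vector bundle
\[
\bigoplus_{v,i}\pi_*\big(L_i(-Z_{v,i})|_{O_{v,i}}\big).
\]
Its codimension equals the rank, so the section is regular. The bundle is filtered by line bundles of the form $o^*L_i\otimes\mathcal L_o$, with $\mathcal L_o$ defined on $\fS'|_{\fS^\circ}$. Since $\fS'$ is smooth, each $\mathcal L_o$ extends to $\fS'$.

Let $\mathrm{pr}:\fS'\times_\fS B_\Gamma\to B_\Gamma$ be the projection. The class
\[
\mathrm{pr}_*\Big(\zeta\cdot\prod_oc_1(o^*L_i\otimes\mathcal L_o)\cap\mathrm{pr}^*\xi_\Gamma\Big)
\]
is invariant by Lemma~\ref{l:ops}. By flat base change, its restriction to $\Sigma_\Gamma$ is the pullback of $\epsilon_*(\zeta|_{\fS^\circ})$. This proves the claim.
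\end{proof}

\subsection{The logarithmic virtual class}

Let $\mathfrak N_\mu\subset\fM_J$ be the closure of the locus where the curve is smooth and $\operatorname{div}(\sigma_i)=\sum_j\mu_{ij}p_j$ for all $i$. Here $p_1,\dots,p_n$ are the markings.

\begin{lemma}\label{l:logclass}
$\Omega^{(X,D)}_{g,\mu,\theta}=\Omega^X([\mathfrak N_\mu])$, and likewise for $X'$.
\end{lemma}

\begin{proof}
Let $\fP$ be the stack of all prestable maps to $[\mathbb A^1/\Gm]^c$. Let $\fP^{\log}$ be the stack of logarithmic maps to this target with contact orders $\mu$. We use three known facts.
\begin{itemize}
\item $\fP^{\log}$ is logarithmically smooth \cite[Proposition 1.6.1]{AW}. So the locus with trivial logarithmic structure is dense in it. This is the locus of smooth curves with $\operatorname{div}(\sigma_i)=\sum_j\mu_{ij}p_j$.
\item $\mbar^{\log}_{g,\mu}(X,D,\beta)=\mbar_{g,n}(X,\beta)\times_\fP\fP^{\log}$. Its virtual class is the virtual pullback of $[\fP^{\log}]$ defined by $T_X(-\log D)$ \cite[Proposition 1.6.5]{AW}.
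\item For a projective snc pair, forgetting the logarithmic structure of a stable map is a finite morphism \cite{Ch,AC}.
\end{itemize}

First we check that $\fP^{\log}\to\fP$ is finite. Given a point $(C,L_i,\sigma_i)$, choose a line bundle $A$ on $C$ such that $A$ and all $A\otimes L_i$ are very ample with vanishing $H^1$. They embed $C$ in a product of $c+1$ projective spaces, to which the $L_i$ extend. The sections $\sigma_i$ lift $C$ to the fiber product of the bundles $\bp(L_i\oplus\oo)$. Give this variety the zero sections as boundary.

By the Euler sequence, its logarithmic tangent bundle along $C$ is a quotient of a sum of copies of $A$ and the $A\otimes L_i$. So its $H^1$ vanishes, and the space of stable maps to this variety is smooth over $\fP$ at the given point. Such charts cover $\fP$, and the third fact gives finiteness.

Next, the map $\fC(\fM)\to\fP$ given by the source curve $\tilde C$ is smooth. Indeed, a contraction deforms uniquely with its source. Line bundles of degree zero on the contracted components descend, together with their sections. The deformations of $H$ are unobstructed.

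By functoriality, we may therefore compute the logarithmic virtual class by applying $u^!$ to the fundamental class of $\fC(\fM)\times_\fP\fP^{\log}$. This stack is finite over $\fC(\fM)$. It maps birationally onto the closure of the locus where $\tilde C=C$ is smooth with the prescribed divisors. Since $\tilde C=C$ is dense in every fiber of the flat map $\fC(\fM)\to\fM$, the class of this closure is the flat pullback of $[\mathfrak N_\mu]$. The lemma follows because $u^!$ commutes with finite pushforward.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:small}]
Apply Proposition~\ref{p:all} to $[\mathfrak N_\mu]$ and use Lemma~\ref{l:logclass}.
\end{proof}

\section{Conclusion of the proof of Theorem~\ref{t:main}}\label{s:end}

\subsection{Ordinary flops}

An ordinary flop has a smooth connected base $S\subset Y$, with two vector bundles $F$ and $F'$ of rank $r+1\ge2$. The exceptional loci are $Z=\bp_S(F)$ and $Z'=\bp_S(F')$, with normal bundles $F'\otimes\oo(-1)$ and $F\otimes\oo(-1)$. The common blow-up has exceptional divisor $E=Z\times_SZ'$. The variety $Y$ is normal.

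\begin{proof}[Proof of Theorem~\ref{t:main}]
(1) Fix $y\in S$, and let $\Pi=\bp(F_y)$ and $\Pi'=\bp(F'_y)$ be the two fibers. The conormal bundle of $\Pi$ in $X$ is a sum of copies of $\oo$ and $\oo(1)$, so its symmetric powers have no $H^1$. Hence a line bundle of degree zero on $\ell$ is trivial on the formal neighborhood of $\Pi$. By the theorem on formal functions, it descends to $Y$ together with its sections. This applies to $K_X$ and to each $\oo(D_i)$.

The flop is therefore small. Condition (S1) holds because the exceptional parts of the three fiber products have dimension $\dim S+2r=N-1$. Condition (S2) holds because $X$ and $X'$ agree in codimension one. Condition (S3) holds for any ample $L$, because $L'\cdot\ell'=-L\cdot\ell$ for a line $\ell'\subset\Pi'$. Moreover, $D_i$ and $D_i'$ are the pullbacks of a Cartier divisor $Y_i$.

It remains to show that $D'$ is snc along $\Pi'$. Let $f$ be a non-trivial linear combination of local equations of the $Y_i$ through $y$. Since $D$ is snc, $df$ vanishes nowhere on $\Pi$. We must prove the same on $\Pi'$. This is clear if $d(f|_S)\ne0$ at $y$.

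Otherwise $df$ is a section of $N^\vee_{Z/X}|_\Pi=F_y'^\vee\otimes\oo(1)$, that is, a bilinear form on $F_y\times F_y'$. On the common blow-up, this form is $df$ viewed as a section of $\oo(-E)|_{\Pi\times\Pi'}$. So the same form arises from $X'$. Since the two ranks are equal, non-vanishing on $\Pi$ and non-vanishing on $\Pi'$ both mean that the form is non-degenerate. Thus $D'$ is snc, and Theorem~\ref{t:small} applies.

(2) Take $g=0$, $n=3$, $\mu=0$ and $\theta=0$. A class $\beta$ above $\theta$ is a multiple of $\ell$, and the contact orders force $D_i\cdot\beta=0$. Hence $\beta=0$. The same holds on $X'$, because $D_i'\cdot\ell'=-D_i\cdot\ell$. Both generating functions are therefore the classical triple products.

If the isometry $\T$ preserved them, it would be a ring isomorphism sending $L$ to $L'$ and $H$ to $H$. Put $m=L\cdot\ell$. On the common blow-up we have $L'=L+mE$, and so
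\begin{align*}
(L'^{2r+1}-L^{2r+1})\,H^{\dim S}&=mE\sum_{i+j=2r}L^iL'^jH^{\dim S}\\
&=(-1)^rm^{2r+1}\,(H^{\dim S}\cdot S)\ne0.
\end{align*}
This is a contradiction. It is an instance of the cup product defect found in \cite{LLW,LLW1}.
\end{proof}

\subsection{Descendants}

In the situation of Theorem~\ref{t:small}, define $\mathcal D^{(X,D)}(z_1,\dots,z_n)$ like $\Omega^{(X,D)}$, but with the descendant factor $\prod_j(z_j-\psi_j)^{-1}$ inserted. The following deduction is the standard one; compare \cite{CT} for simple flops without boundary.

\begin{cor}\label{c:desc}
There is a correspondence $\mathbb U(z)\in H_*(X\times_YX')\otimes\cc[z^{-1}]$ such that, after analytic continuation,
\[
\prod_j\mathbb U(z_j)\,q^{L/z_j}\ \mathcal D^{(X,D)}=\prod_jq^{L'/z_j}\ \mathcal D^{(X',D')}.
\]
Here the $j$-th factor acts at the $j$-th marking. The correspondence depends on the path of continuation, but not on $q$, $D$, $g$, $\mu$ or $\theta$.
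\end{cor}

\begin{proof}
Summing over the non-zero classes $\beta$ contracted in $Y$, put
\[
\mathcal S(z)=\mathrm{id}+\sum_\beta q^{L\cdot\beta}\,\ev_*\frac{[\mbar_{0,2}(X,\beta)]^{\vir}}{z-\psi_1}.
\]
We view this as a correspondence on $X$ over $Y$, acting from the second marking to the first. By dimension, it is unipotent and polynomial in $z^{-1}$.

Let $\bar\psi_j$ be the cotangent class of $M$. On $\fC$, the difference $\psi_j-\bar\psi_j$ is the boundary divisor where the $j$-th marking lies on a contracted tree. Splitting along this divisor, as in \cite{KM}, gives
\[
\mathcal D^{(X,D)}=\prod_j\frac{\mathcal S(z_j)}{z_j-\bar\psi_j}\ \Omega^{(X,D)}.
\]
Put $\tilde{\mathcal S}=q^{L/z}\mathcal S$. The divisor equation and the topological recursion relation give
\[
zq\partial_q\tilde{\mathcal S}=\tilde{\mathcal S}\circ(L*),
\]
where $L*$ is extremal quantum multiplication, viewed as a correspondence over $Y$. The same formulas hold on $X'$.

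By Theorem~\ref{t:abs} with $(g,n,\theta)=(0,3,0)$, the correspondence $L*$ is rational in $q$, and $\T\circ(L*)=(L'*)\circ\T$. Hence $\tilde{\mathcal S}$ continues along any path avoiding the poles of $L*$, and $\mathbb U=\tilde{\mathcal S}'\,\T\,\tilde{\mathcal S}^{-1}$ is independent of $q$. The assertion now follows from Theorem~\ref{t:small}.
\end{proof}

\subsection{Comments on general flops}

One would like a logarithmic comparison for every flop of smooth projective varieties. We have not proved this. Proposition~\ref{p:ode} does not use smallness. However, if the fiber products over $Y$ have dimension greater than $N$, bridges can contribute in Step 3 of the proof of Proposition~\ref{p:loc}. One then expects a comparison through a sum over graphs, rather than an equality of ancestors.

We also do not determine the poles of the rational functions. Finally, Section~\ref{s:ode} uses the Leray filtration and the finite dimensionality of cohomology, so our identities are proved in homology and not in Chow groups.

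\begin{thebibliography}{99}

\bibitem{AC} D.~Abramovich and Q.~Chen, \emph{Stable logarithmic maps to Deligne--Faltings pairs II}, Asian J. Math. 18 (2014).

\bibitem{AMW} D.~Abramovich, S.~Marcus and J.~Wise, \emph{Comparison theorems for Gromov--Witten invariants of smooth pairs and of degenerations}, Ann. Inst. Fourier 64 (2014).

\bibitem{AW} D.~Abramovich and J.~Wise, \emph{Birational invariance in logarithmic Gromov--Witten theory}, Compos. Math. 154 (2018).

\bibitem{Be} K.~Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. 127 (1997).

\bibitem{CT} J.-C.~Chen and H.-H.~Tseng, \emph{Descendant and Fourier--Mukai equivalences for simple flops}, arXiv:2604.09962.

\bibitem{Ch} Q.~Chen, \emph{Stable logarithmic maps to Deligne--Faltings pairs I}, Ann. of Math. 180 (2014).

\bibitem{CGT} T.~Coates, A.~Givental and H.-H.~Tseng, \emph{Virasoro constraints for toric bundles}, Forum Math. Pi 12 (2024).

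\bibitem{DS} A.~D\"anzer and Y.~Schuler, \emph{Gromov--Witten theory of the local model of the standard flop}, arXiv:2611.01260.

\bibitem{EG1} D.~Edidin and W.~Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).

\bibitem{EG2} D.~Edidin and W.~Graham, \emph{Riemann--Roch for equivariant Chow groups}, Duke Math. J. 102 (2000).

\bibitem{FL} H.~Fan and Y.-P.~Lee, \emph{Towards a quantum Lefschetz hyperplane theorem in all genera}, Geom. Topol. 23 (2019).

\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{Gi} A.~Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem{GW} E.~Gonz\'alez and C.~Woodward, \emph{A wall-crossing formula for Gromov--Witten invariants under variation of GIT quotient}, arXiv:1208.1727.

\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

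\bibitem{GS} M.~Gross and B.~Siebert, \emph{Logarithmic Gromov--Witten invariants}, J. Amer. Math. Soc. 26 (2013).

\bibitem{GYY} Z.~Gu, S.~Yu and T.~Y.~Yu, \emph{Quantum cohomology of variations of GIT quotients and flips}, arXiv:2508.15770.

\bibitem{Ir} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem{ILLW} Y.~Iwao, Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang, \emph{Invariance of Gromov--Witten theory under a simple flop}, J. Reine Angew. Math. 663 (2012).

\bibitem{KM} M.~Kontsevich and Yu.~Manin, \emph{Relations between the correlators of the topological sigma-model coupled to gravity}, Comm. Math. Phys. 196 (1998).

\bibitem{Kr} A.~Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math. 138 (1999).

\bibitem{LLQW} Y.-P.~Lee, H.-W.~Lin, F.~Qu and C.-L.~Wang, \emph{Invariance of quantum rings under ordinary flops III: a quantum splitting principle}, Camb. J. Math. 4 (2016).

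\bibitem{LLW} Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang, \emph{Flops, motives, and invariance of quantum rings}, Ann. of Math. 172 (2010).

\bibitem{LLW1} Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang, \emph{Invariance of quantum rings under ordinary flops I: quantum corrections and reduction to local models}, Algebr. Geom. 3 (2016).

\bibitem{LLW2} Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang, \emph{Invariance of quantum rings under ordinary flops II: a quantum Leray--Hirsch theorem}, Algebr. Geom. 3 (2016).

\bibitem{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. 145 (2001).

\bibitem{Ma} C.~Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).

\bibitem{MP} D.~Maulik and R.~Pandharipande, \emph{A topological view of Gromov--Witten theory}, Topology 45 (2006).

\bibitem{MR} D.~Maulik and D.~Ranganathan, \emph{Gromov--Witten theory, degenerations, and the tautological ring}, arXiv:2510.04779.

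\bibitem{MM} A.~Musta\c{t}\u{a} and A.~Musta\c{t}\u{a}, \emph{Gromov--Witten invariants for varieties with $\cc^*$ action}, arXiv:1505.01471.

\bibitem{Th} M.~Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).

\bibitem{Wl} J.~W{\l}odarczyk, \emph{Birational cobordisms and factorization of birational maps}, J. Algebraic Geom. 9 (2000).

\bibitem{Yo} F.~You, \emph{Relative quantum cohomology under birational transformations}, arXiv:2204.00509.

\end{thebibliography}

\end{document}
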